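\documentclass[10pt]{article}
\usepackage[hscale=0.8,vscale=0.8]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newcommand{\ttlpar}[1]{\smallskip\noindent\textbf{#1}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\RankPrefix}{RankPrefix}
\DeclareMathOperator{\SelectPrefix}{SelectPrefix}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lcp}{lcp}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Prefix Queries on Sequences of Strings:\\
Rank in Less Space, and Lower Bounds for Select}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Wavelet Trie answers \emph{prefix rank} and \emph{prefix select} queries one level at a time, which takes logarithmic time on $n$ strings of $\log n$ bits. The space needed to go faster also governs compressed suffix arrays and planar range searching. We improve both an upper and a lower bound on it.

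We give a deterministic data structure for prefix rank with optimal $O(\log\log n)$ query time in $O(n\log\log n/\log\log\log n)$ words. The same bounds hold for planar orthogonal range emptiness, improving the $O(n\log\log n)$ words obtained by Chan, Larsen and P\u{a}tra\c{s}cu in 2011.

We then prove that prefix select in $Cn\log n$ bits, with $t$ probes to $w$-bit cells, requires $(10^4C)^t=\Omega(\log n/\log w)$, even with bounded error. Hence suffix array access in $O(N)$ bits takes $\Omega(\log\log N)$ time on binary texts of length $N$. The previous bound was $\Omega(\log\log N/\log\log\log N)$. In succinct space, we show that the lower bound for prefix select grows with the inverse of the redundancy.
\end{abstract}

\section{Introduction}

Logs, database columns and texts can all be stored as sequences of strings. Grossi and Ottaviano~\cite{GO} introduced the Wavelet Trie to keep such a sequence compressed and searchable by prefix. A query pays for every trie node on its path. They asked whether the structure can be balanced, and how it would behave in external memory. Even a perfectly balanced trie has logarithmic height, so we study the underlying question: how much space does it take to skip the levels?

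\ttlpar{Prefix queries.}
For $S=\langle s_0,\dots,s_{n-1}\rangle$, the two operations are as follows.
\begin{itemize}
\item $\RankPrefix(v,x)$: the number of positions $e<x$ such that $v$ is a prefix of $s_e$.
\item $\SelectPrefix(v,k)$: the $k$-th position $e$, counting from $0$, such that $v$ is a prefix of $s_e$.
\end{itemize}
We consider static sequences of strings of $\log n$ bits.

\ttlpar{Motivation.}
This case captures two classical problems. Kempa and Kociumaka showed that $\SelectPrefix$ is equivalent to suffix array access, and that $\RankPrefix$ is essentially equivalent to ranking a pattern among the suffixes of a text~\cite{KK1,KK2}. If we read $(e,s_e)$ as a point, $\SelectPrefix$ is the mirror image of the \emph{ball inheritance} problem, on which the best published bounds for planar range emptiness rest~\cite{CLP}.

These problems share one trade-off, which goes back to Chazelle~\cite{Cha} and to Grossi and Vitter~\cite{GV}. With $O(n\log_B\log n)$ words, $\SelectPrefix$ takes $O(B\log_B\log n)$ time, and $\RankPrefix$ and range emptiness take $O(\log\log n)$ more~\cite{CLP}. The last two need $\Omega(\log\log n)$ time in $n\log^{O(1)}n$ space~\cite{BN,PT}. The trade-off attains that time only with $\Theta(n\log\log n)$ words.

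\ttlpar{Results.}
Table~\ref{tab:bounds} lists our bounds. Earlier structures compare a query with a stored element by first retrieving the element. We make the comparison without retrieval. The query supplies a guess of where the element lies many levels away, and a constant-time \emph{round trip} checks the guess exactly. The factor $B$ is then paid once instead of $\log_B\log n$ times (Section~\ref{sec:upper}).

Our lower bounds are in the cell-probe model and assume nothing about the encoding (Section~\ref{sec:lower}). The first holds for every cell size $w\ge\log n$, so it also gives $\Omega(\log\log_w n)$ block transfers for linear space in external memory. For comparison, $O(t)$ time is achievable with $O(nt\log^{1/t}n)$ words~\cite{CLP,KK3}. Section~\ref{sec:other} gives the consequences for points and texts.

We do not close the gap for linear space. There $\SelectPrefix$ now lies between $\Omega(\log\log n)$ and $O(\log^\gamma n)$, for any constant $\gamma>0$.

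\begin{table}[htbp]
\centering\small
\begin{tabular}{llll}\toprule
\textbf{Query}&\textbf{Given}&\textbf{Previous}&\textbf{This paper}\\\midrule
$\RankPrefix$, emptiness&$O(\log\lambda)$ time&$O(n\log\lambda)$ words \cite{CLP}&$O(n\log\lambda/\log\log\lambda)$ words\\
$\RankPrefix$, emptiness&$O(n\log_B\lambda)$ words&$O(B\log_B\lambda)$ time \cite{CLP}&$O(B+\log\lambda)$ time\\
$\SelectPrefix$&$O(n)$ words&$\Omega(\log\lambda/\log\log\lambda)$ \cite{GL,KK2}&$\Omega(\log\lambda)$\\
$\SelectPrefix$&$(1+\varepsilon)n\lambda$ bits&$\Omega(\log\lambda/\log\log\lambda)$ \cite{GL,KK2}&$\Omega(\varepsilon^{-1}\log\lambda/\log\log\lambda)$\\\bottomrule
\end{tabular}
\caption{Bounds for $\lambda=\log n$ and words of $\Theta(\lambda)$ bits. The last two rows bound the query time. The range of $\varepsilon$ is given in Theorem~\ref{thm:succinct}.}
\label{tab:bounds}
\end{table}

\ttlpar{Related work.}
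The closest upper bound is that of Chan, Larsen and P\u{a}tra\c{s}cu~\cite{CLP}, whose hierarchy of skips and reduction from range emptiness we keep. Thankachan~\cite{Tha} and Kempa and Kociumaka~\cite{KK3} recently sped up inverse suffix arrays, which correspond to $\RankPrefix(v,x)$ when $v$ is a prefix of $s_x$. We make no such assumption. Our buckets borrow from fractional cascading~\cite{CG} and monotone hashing~\cite{BBPV}. Finding the relevant scale before paying its branching factor is an idea used for the greater-than problem in~\cite{MPP}.

The closest lower bound is $\Omega(\log\log n/(\log C+\log\log\log n))$ for $Cn$ words. Gr{\o}nlund and Larsen~\cite{GL} proved it for ball inheritance, and it was carried over to prefix select and suffix arrays in~\cite{KK2}. Golynski~\cite{Gol} bounded the redundancy of structures that support both access and select. From~\cite{Gol,GL} we take the idea that queries meeting at a cell reveal part of the input, and we combine it with cell sampling~\cite{PTW}. Lemma~\ref{lem:cover} uses an extremal choice like those in sunflower arguments~\cite{ALWZ}. Lemma~\ref{lem:switch} follows Razborov's method for the switching lemma~\cite{Raz}.

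\section{Preliminaries}

\ttlpar{Model.}
Logarithms are binary. We let $n=2^\lambda$ and assume that every string has $\lambda$ bits. Padding brings any sequence of equal-length strings of at most $\log n+O(1)$ bits to this form. Positions are also read as $\lambda$-bit strings, and $\lcp$ is the length of the longest common prefix. Upper bounds are for the word RAM with $\Theta(\lambda)$-bit words and polynomial preprocessing time.

\ttlpar{Nodes and handles.}
We keep all $2n-1$ nodes of the uncompacted trie, so a node is a binary string $v$ of length at most $\lambda$. Its \emph{elements} form the set $E_v=\{e: v\text{ is a prefix of }s_e\}$, and $\rank_v(x)=|E_v\cap[0,x)|$. The \emph{handle} of $e\in E_v$ at depth $|v|$ is $(v,\rank_v(e))$. It identifies $e$, and at the root its second component is $e$ itself.

With one stored offset per node, the $n$ handles of a depth index an array. The Wavelet Tree~\cite{GGV} takes $O(n)$ words. In constant time it computes $\rank_{v0}(x)$ and $\rank_{v1}(x)$ from $\rank_v(x)$, and moves a handle down one level.

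\ttlpar{Standard tools.}
We use three structures with constant worst-case query time: static dictionaries in linear space~\cite{FKS}, select on $k$ bits in $O(k)$ bits~\cite{RRR}, and range minimum or maximum positions on $k$ values in $O(k)$ bits, with no access to the values~\cite{FH}. We also use the following form of blind search~\cite{GORR}, proved in Appendix~\ref{app:blind}.

\begin{lemma}\label{lem:blind}
A sorted list of $k\le\lambda^2$ distinct $\lambda$-bit keys has an index of $O(k\log\lambda)$ bits that counts the keys smaller than a given $x$. A query takes $O(1)$ time and $O(1)$ calls to a procedure that, given $i$, returns the $\lcp$ of $x$ and the $i$-th key. All indexes share tables of $o(n)$ bits.
\end{lemma}

\section{Prefix Rank by Round Trips}\label{sec:upper}

Let $\tau=\lceil\log\lambda\rceil$. A depth is \emph{marked} if it is a multiple of $\tau$ or equals $\lambda$, and a node is marked if its depth is. A \emph{dyadic interval} is the set of positions with a given prefix, which we call its \emph{name}.

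\begin{definition}
The \emph{buckets} of the root are the singletons. The buckets of any other marked node $v$ are the maximal dyadic intervals containing at most $\lambda^2$ elements of $E_v$. The \emph{base} of a bucket is $\rank_v$ of its left endpoint. The \emph{offset} of $e\in E_v$ is $\rank_v(e)$ minus the base of its bucket.
\end{definition}

The buckets of a node partition $[0,n)$. They are \emph{nested}: if $u$ is a marked ancestor of $v$, then $E_v\subseteq E_u$, so each bucket of $u$ lies within a bucket of $v$.

\begin{lemma}\label{lem:buckets}
In $O(n)$ words we can do the following for every marked node $v$.
$(i)$~Given a name, decide in $O(1)$ time whether it is a bucket of $v$, and get its base and number of elements.
$(ii)$~Given a handle at $v$, find its bucket in $O(1)$ time.
$(iii)$~Given a position, find the bucket of $v$ containing it in $O(\log\lambda)$ time.
\end{lemma}
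\begin{proof}
The buckets of $v$ are the leaves of a full binary tree of dyadic intervals. If $v$ is not the root, each internal interval has more than $\lambda^2$ elements, so there are at most $\lambda|E_v|/\lambda^2$ of them. Hence all these trees together have $O(n)$ intervals. We store them in a dictionary keyed by node and name. This gives $(i)$, and $(iii)$ follows by binary search on the length of the name.

For $(ii)$, store each handle's offset, and keep the nonempty buckets in a second dictionary keyed by node and base. The offsets take $O(n(\lambda/\tau)\log\lambda)=O(n\lambda)$ bits.
\end{proof}

\ttlpar{Addresses.}
The \emph{address} of $e$ at a marked node consists of the length $\ell$ of its bucket's name and its offset $o$. It takes $O(\log\lambda)$ bits. To \emph{resolve} $(\ell,o)$ at a node $u$ with a position $z$, look up the $\ell$-bit prefix of $z$ among the buckets of $u$. If it is a bucket with more than $o$ elements, return the handle of the element with offset $o$. Otherwise fail. This takes constant time. Resolving the address of $e$ at the correct node, with any $z$ in the bucket of $e$, returns the handle of $e$.

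\ttlpar{Windows.}
Fix an integer $2\le B\le\lambda$, and let $J$ be least such that $\tau B^J\ge\lambda$. For $0\le j\le J$, the \emph{hubs of scale $j$} are the depth $\lambda$ and the depths divisible by $\tau B^j$. Two consecutive hubs $a<b$ delimit a \emph{window} $[a,b]$ of that scale. A window of scale $j+1$ consists of at most $B$ windows of scale $j$, and the only window of scale $J$ is $[0,\lambda]$.

For every window $[a,b]$ of every scale, the handles of each element $e$ store the following.
\begin{enumerate}
\item Each handle at a marked depth in $[a,b]$ stores the addresses of $e$ at depths $a$ and $b$.
\item The handles at $a$ and $b$ store the addresses of $e$ at all marked depths in $[a,b]$.
\item The handle at $a$ stores bits $a+1,\dots,b$ of $s_e$.
\item The handle at $b$ stores the bits that extend the name of its bucket to the name of the bucket of $e$ at depth $a$.
\end{enumerate}
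For one element and one scale, items 1 and 2 amount to $O(\lambda/\tau)$ addresses, and item 3 to $\lambda$ bits. The lengths in item 4 telescope to at most $\lambda$. Only item 4 has variable length; we concatenate its fields and delimit them with a select bitvector. Each scale thus takes $O(n)$ words, and the total is $O(n\log_B\lambda)$.

\begin{lemma}[Moves]\label{lem:move}
From the handle of $e$ at either end of a window, we can compute its handle at any marked depth $d$ of the window in $O(1)$ time.
\end{lemma}
\begin{proof}
Item 2 gives the address at $d$. The node at $d$ comes from item 3 if we start at $a$, and is a prefix of the current node if we start at $b$. In both cases we know the bucket of $e$ at $a$, using item 4 in the second. By nesting, any position in that bucket resolves the address.
\end{proof}

A handle in the interior of a window does not have enough information to move to an end. It can, however, check a guess.

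\begin{lemma}[Round trips]\label{lem:trip}
Given the handle of $e$ at a marked depth $d$ of a window $[a,b]$, we can decide in $O(1)$ time
$(i)$~whether a given position $x$ lies in the bucket of $e$ at depth $a$, and
$(ii)$~whether a given string $y$ shares its first $b$ bits with $s_e$.
A positive answer comes with the handle of $e$ at $a$ or at $b$, respectively.
\end{lemma}
\begin{proof}
$(i)$ The node of $e$ at depth $a$ is a prefix of the current node. Resolve there, with $x$, the address from item 1. If this fails, answer no. Otherwise we obtain the handle of an element $e'$ whose bucket contains $x$. Move it to depth $d$ by Lemma~\ref{lem:move}, and answer yes if and only if the result is the handle we started from.

If we answer yes, then $e'=e$, so $x$ lies in the bucket of $e$. Conversely, if $x$ lies in that bucket, the resolution returns $e$ and we answer yes.

$(ii)$ Let $u$ be the $b$-bit prefix of $y$, and let $z$ be any position in the bucket of $e$ at depth $d$. Resolve at $u$, with $z$, the address of $e$ at depth $b$. If this succeeds, move the result to depth $d$ and compare handles as before. Equality implies $e\in E_u$. Conversely, if $e\in E_u$, then $z$ lies in its bucket at $u$ by nesting, so the resolution returns $e$.
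\end{proof}

\begin{lemma}[Comparisons]\label{lem:compare}
Given the handle of $e$ at a marked depth $d$, we can compute $\lcp(e,x)$ for any position $x$, and $\lcp(s_e,y)$ for any $\lambda$-bit string $y$, in $O(B+\log\log\lambda)$ time.
\end{lemma}
\begin{proof}
Let $a_j$ be the largest hub of scale $j$ that is at most $d$, so that $d=a_0\ge\dots\ge a_J$. Call $j$ \emph{good} if $x$ lies in the bucket of $e$ at depth $a_j$. By nesting, the good scales form an initial segment. Each scale is tested in constant time, by Lemma~\ref{lem:buckets} if $a_j=d$ and by Lemma~\ref{lem:trip} otherwise.

It suffices to find either $e$ or a bucket of $e$ that does not contain $x$, because the name of such a bucket includes the first mismatch. If scale $0$ is not good, we have one. Otherwise binary search finds the last good scale $j$, together with the handle at $a_j$. If $j<J$, at most $B$ moves across windows of scale $j$ lead to depth $a_{j+1}$, where the bucket excludes $x$. If $j=J$, then $a_J\in\{0,\lambda\}$, and at most one move leads to the root and gives $e$.

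For $y$, let $b_j$ be the smallest hub of scale $j$ that is at least $d$, and call $j$ good if $\lcp(s_e,y)\ge b_j$. The same search, with downward moves, finds either $s_e$ or a prefix of $s_e$ that is not a prefix of $y$.
\end{proof}

\ttlpar{Prefix rank.}
To answer $\RankPrefix(v,x)$ for $x<n$, let $u$ be the longest marked prefix of $v$. Find the bucket of $u$ containing $x$. Each bucket stores the index of Lemma~\ref{lem:blind} on its elements, for $O(n\lambda)$ bits in total. The handle of its $i$-th element is obtained by adding $i$ to the base, so Lemma~\ref{lem:compare} answers the calls of the index. This yields $\rank_u(x)$. Fewer than $\tau$ steps in the Wavelet Tree then yield $\rank_v(x)$. For $x=n$ we return the stored value $|E_v|$. We have proved the following.

\begin{theorem}\label{thm:rank}
For $2\le B\le\log n$, there is a deterministic data structure of $O(n\log_B\log n)$ words that answers $\RankPrefix$ in $O(B+\log\log n)$ time. In particular, $O(n\log\log n/\log\log\log n)$ words suffice for $O(\log\log n)$ time.
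\end{theorem}

\section{Lower Bounds for Prefix Select}\label{sec:lower}

In this section memory consists of cells of $w\ge\lambda$ bits, and a query makes at most $t\ge1$ adaptive probes. Computation is free, and preprocessing and queries may share random bits. We assume that $n$ is large enough.

\ttlpar{Main results.}
The first theorem concerns linear and larger space, and the second concerns succinct space.

\begin{theorem}\label{thm:lower}
Let $C\ge1$. If a data structure of $Cn\log n$ bits answers each $\SelectPrefix$ query correctly with probability at least $2/3$, then $(10^4C)^t=\Omega(\log n/\log w)$. For $w=\log^{O(1)}n$ this gives $t=\Omega(\log\log n/\log(2C))$.
\end{theorem}

\begin{theorem}\label{thm:succinct}
Let $w=\Theta(\log n)$ and $2^{-\sqrt{\log\log n}}\le\varepsilon\le1/8$. A deterministic data structure for $\SelectPrefix$ in $(1+\varepsilon)n\log n$ bits needs $t=\Omega(\varepsilon^{-1}\log\log n/\log\log\log n)$ probes.
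\end{theorem}

Both proofs use the same inputs and the same encoding lemma.

\ttlpar{Hard sequences.}
Fix an integer $b\le\lambda$ and let $m=\lfloor\lambda/b\rfloor$. Write a position as $c\,x_m\cdots x_1$, where each digit $x_i$ has $b$ bits and $c$ has $\lambda-mb$ bits. A \emph{wire of level $i$} is a pair $(c\,x_m\cdots x_{i+1};\,y_1\cdots y_i)$, where the $y$'s are also $b$-bit digits. Each level has $n$ wires, and those of level $0$ are the positions.

For each $1\le i\le m$ and each value of $(c\,x_m\cdots x_{i+1};\,y_1\cdots y_{i-1})$, choose an independent uniform permutation $\pi$ of the digits. For every digit $x_i$, connect
\[
(c\,x_m\cdots x_{i+1}x_i;\ y_1\cdots y_{i-1})\quad\text{to}\quad
(c\,x_m\cdots x_{i+1};\ y_1\cdots y_{i-1}\,\pi(x_i)).
\]
This partitions the wires into $n$ paths, one from each position $e$. The $i$-th edge of the path is \emph{step $i$} of $e$. If the path ends at $(c;y_1\cdots y_m)$, set $s_e=y_1\cdots y_m\,c$. Two wires of a path determine all its wires between them.

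The set $E_{y_1\cdots y_i}$ has exactly one position for each value $k$ of $c\,x_m\cdots x_{i+1}$. Hence $\SelectPrefix(y_1\cdots y_i,k)$ is the start of the path through the wire $(k;y_1\cdots y_i)$. We consider only these $nm$ queries, for $1\le i\le m$. We call the one at level $i$ on the path of $e$ \emph{query $i$ of $e$}.

\ttlpar{Sampling the cells.}
Fix a deterministic data structure, which may err, and an input. A cell is \emph{popular} if more than $w^2$ of the queries probe it. We \emph{keep} all popular cells, and each other cell independently with probability $p$.

For an element $e$, let $I\subseteq\{1,\dots,m\}$ be the set of its correctly answered queries. For $i\in I$, let $P_i$ list the distinct unpopular cells probed by query $i$, in order of first probe, followed by a symbol $\bot$. Query $i$ \emph{reaches} an entry of $P_i$ if all earlier entries are kept. The lists do not depend on the sample.

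\begin{definition}
Step $s$ of $e$ is \emph{covered} if two queries $i,j\in I$ with $i<s\le j$ reach a common entry, or if a query $j\in I$ with $j\ge s$ reaches $\bot$.
\end{definition}

\begin{lemma}[Encoding]\label{lem:encode}
Suppose the structure has $Z$ bits and $t\le w$. Let $U$ be the expected total number of uncovered steps, over the input and the sample. Then
\[
nmb\ \le\ pZ+Z/w+nm(3+4\log w)+bU.
\]
\end{lemma}
\begin{proof}
We encode the permutations, whose entropy is $(nm/2^b)\log(2^b!)\ge nm(b-2)$.

First write a bitmap of the kept cells, in $Z/w$ bits, and then their contents. There are at most $nmt/w^2$ popular cells, so the contents take at most $nm+pZ$ bits in expectation. The decoder can now run each query until it finishes or requests a cell that is not kept.

Next write a label for each query. If query $j$ of $e$ is correct and reaches $\bot$, the label says so. The decoder learns $e$, and with it steps $1,\dots,j$. Otherwise, if $j$ is correct, take the smallest correct query $i<j$ of $e$ that reaches a cell also reached by $j$, if there is one. The label gives the probe of $j$ that requests this cell, and the index of $i$ among the queries whose runs request it. There are at most $w^2$ such queries. The decoder learns two wires of one path, and with them steps $i+1,\dots,j$. In all other cases the label is blank. A label has at most $w^3+2$ values and fits in $4\log w$ bits.

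The decoder now knows exactly the covered steps. For each wire whose outgoing step is unknown, in a fixed order, write the value of its permutation in $b$ bits. The code is self-delimiting, so its expected length is at least the entropy.
\end{proof}

\subsection{Linear and larger space}

Queries that probe different cells survive independently, while queries that share cells tend to meet. The next lemma shows that every mixture of the two covers many steps.

\begin{lemma}[Covering]\label{lem:cover}
Let $\kappa=100/p$. The expected number of covered steps of $e$ is at least $(|I|-12\kappa^t)/6$.
\end{lemma}
\begin{proof}
We show that every $I'\subseteq I$ with $|I'|\ge12\kappa^t$ has a nonempty subset $F$ such that, in expectation, at least $|F|/6$ steps with index in $F$ are covered. Removing such sets one after another proves the lemma.

A \emph{candidate} is a triple $(F,z,r)$ with $F\subseteq I'$ and $0\le r\le t$, such that in every $P_i$ with $i\in F$ the entry $z$ occurs and has at most $r$ entries before it. Choose a candidate maximizing $|F|\kappa^{-r}$. Since $(I',\bot,t)$ is a candidate, $|F|\ge12$.

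For $i\in F$, let $A_i$ be the set of cells before $z$ in $P_i$. For $c\in A_i$, let $a_i(c)$ be $r$ minus the number of entries before $c$. For fixed $i$, these are distinct positive integers. Let $N(c,a)$ count the $i\in F$ with $c\in A_i$ and $a_i(c)=a$. These queries form a candidate with entry $c$ and bound $r-a$, so maximality gives $N(c,a)\le|F|\kappa^{-a}$. Also $\sum_cN(c,a)\le|F|$. Therefore
\[
\sum_c N(c,a)\,N(c,a')\ \le\ |F|^2\kappa^{-\max(a,a')}.
\]

Let $X_i=p^{-|A_i|}$ if query $i$ reaches $z$, and $X_i=0$ otherwise. Then $X_i$ has mean $1$, and $\Cov(X_i,X_j)=p^{-|A_i\cap A_j|}-1\ge0$. If $|A_i\cap A_j|=k\ge1$, some common cell $c$ has $a_i(c)\ge k$. Charging each such ordered pair $(i,j)$ to that cell gives
\[
\sum_{i,j\in F}\Cov(X_i,X_j)\ \le\ \sum_{a,a'\ge1}p^{-\max(a,a')}\sum_cN(c,a)N(c,a')
\ \le\ |F|^2\sum_{d\ge1}\frac{2d-1}{100^d}\ <\ \frac{|F|^2}{64}.
\]
As the covariances are nonnegative, this bounds the variance of $\sum_{i\in F'}X_i$ for every $F'\subseteq F$. If $|F'|\ge|F|/4$, Chebyshev's inequality shows that some query of $F'$ reaches $z$ with probability at least $3/4$.

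Apply this to the smallest $\lceil|F|/4\rceil$ and the largest $\lceil|F|/4\rceil$ members of $F$. With probability at least $1/2$ both groups reach $z$. Then all remaining indices of $F$ are covered, and there are at least $|F|/2-2\ge|F|/3$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $b=\lceil300\log w\rceil$, $m=\lfloor\lambda/b\rfloor$ and $p=1/(100C)$, so that $\kappa=10^4C$. Since $\kappa^t\ge1$, it suffices to prove $36\kappa^t>m$. Suppose otherwise. Then $t\le m\le w$ and $C\le m$.

Fix the random bits so that, on average over the hard sequences, at least $2nm/3$ queries are correct. By Lemma~\ref{lem:cover}, at least $(2nm/3-nm/3)/6=nm/18$ steps are covered in expectation. With $Z\le Cn\lambda$ we have $Z/w\le nm$ and $pZ\le n\lambda/100\le nmb/50$. Lemma~\ref{lem:encode} then gives
\[
b/18-b/50\ \le\ 4+4\log w\ \le\ 8\log w.
\]
The left side exceeds $10\log w$, a contradiction.
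\end{proof}

\subsection{Succinct space}

Here we discard only a small fraction of the cells, and almost all steps must be covered.

\begin{lemma}\label{lem:switch}
Suppose all queries are correct. Let $q=1-p\le1/2$, and let $K\ge8tq$ be a positive integer. The expected number of uncovered steps of $e$ is at most $2(K+1)^2K^K+m2^{-K}$.
\end{lemma}
\begin{proof}
Let $D$ be the set of discarded cells. Under $D$, query $i$ \emph{stops} at the first entry of $P_i$ in $D\cup\{\bot\}$. For a step $s$, put $R=D\cap P_s$. Then $\Pr[|R|>K]\le\binom tKq^K\le2^{-K}$, which accounts for the second term.

Suppose that $s$ is uncovered and $|R|=k\le K$. Then the queries stopping at any one entry are all smaller than $s$, or all at least $s$. We show how to recover $(D,s)$ from $D'=D\setminus R$ and a short description.

We maintain a known subset $R'\subseteq R$ and the entry $z$ at which $s$ stops under $D'\cup R'$. Initially $R'=\emptyset$ and $z=\bot$. Let $G$ be the set of queries stopping at $z$ under $D$, and $G'$ the set stopping there under $D'\cup R'$. The set $G'$ is known and contains $s$. If all members of $G$ are smaller than $s$, let $j=\max G'$; otherwise let $j=\min G'$. One bit specifies $j$, and either $j=s$ or $j\notin G$.

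If $j\ne s$, then $j$ stops before $z$ under $D$, so $P_j$ contains a cell of $R\setminus R'$. We give its place in $P_j$ and one bit saying whether it precedes $z$ in $P_s$. This updates $R'$ and $z$, and we repeat. When $j=s$, we give the places in $P_s$ of the remaining cells of $R$.

Including the number of rounds, there are at most $2(k+1)(4t)^k$ descriptions. The probability of $D$ is $(q/p)^k$ times that of $D'$. Summing over $D'$, the expected number of uncovered steps with $|R|=k$ is at most $2(k+1)(4tq/p)^k\le2(k+1)K^k$. Summing over $0\le k\le K$ gives the first term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:succinct}]
Take $b=\lceil\sqrt\lambda\,\rceil$, $q=4\varepsilon$ and $K=\lfloor\log m/(2\log\log m)\rfloor$. Suppose $t\le K/(8q)$, which implies $t\le w$. We have $K^K\le\sqrt m$ and $2^{-K}=o(\varepsilon)$, so Lemma~\ref{lem:switch} gives $U\le\varepsilon nm$. Moreover $pZ\le(1-3\varepsilon)n\lambda$. Lemma~\ref{lem:encode} yields
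\[
n\lambda\ \le\ (1-2\varepsilon)n\lambda+O(n\sqrt\lambda\log\lambda),
\]
which is false for large $n$. Hence $t>K/(32\varepsilon)$.
\end{proof}

\section{Other Query Problems}\label{sec:other}

\ttlpar{Range emptiness.}
A planar point set in rank space is $\{(e,s_e)\}$ for a permutation $S$. A query asks whether $[x_1,x_2)\times[y_1,y_2]$ contains a point. We follow the reduction of~\cite{CLP}, with comparisons in place of ball inheritance. At each depth we store range minimum and maximum structures on the strings in handle order, for $O(n)$ words in total.

If $y_1=y_2$, two $\RankPrefix$ queries give the answer. Otherwise let $u$ be the longest common prefix of $y_1$ and $y_2$. The rectangle contains a point exactly when some $e\in E_{u0}\cap[x_1,x_2)$ has $s_e\ge y_1$, or some $e\in E_{u1}\cap[x_1,x_2)$ has $s_e\le y_2$.

For the first test, two $\RankPrefix$ queries give the range of handles at $u0$. If it is nonempty, a range maximum query gives the handle with the largest string. We move this handle down fewer than $\tau$ levels to a marked depth and compute $\lcp(s_e,y_1)$ by Lemma~\ref{lem:compare}. Either $s_e=y_1$, or the next bit of $y_1$ gives their order. The second test is symmetric.

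\begin{theorem}
For $2\le B\le\log n$, planar orthogonal range emptiness on $n$ points in rank space can be solved deterministically in $O(n\log_B\log n)$ words and $O(B+\log\log n)$ time. In particular, optimal $O(\log\log n)$ time is achieved in $O(n\log\log n/\log\log\log n)$ words.
\end{theorem}

\ttlpar{Pattern ranking.}
Pattern ranking asks how many suffixes of a text are smaller than a pattern. By~\cite{KK1}, a $\RankPrefix$ structure with $Z(N)$ bits and query time $Q(N)$ on $N$-bit inputs gives a pattern ranking structure for binary texts of length $N$. It takes $O(Z(N'))$ bits and $O(M/\log N+\log\log N+Q(N'))$ time on packed $M$-bit patterns, where $N'=O(N)$. We apply this to Theorem~\ref{thm:rank}.

\begin{corollary}
A binary text of length $N$ has a deterministic index of $O(N\log\log N/\log\log\log N)$ bits that ranks a packed $M$-bit pattern in $O(M/\log N+\log\log N)$ time.
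\end{corollary}

\ttlpar{Range reporting.}
Each query of Section~\ref{sec:lower} asks for the only point in a rectangle. Both lower bounds therefore hold for planar range reporting with a single output point. For $\varepsilon=o(1/\log\log\log n)$, Theorem~\ref{thm:succinct} exceeds the $\Omega(\log\log n)$ bound inherited from predecessor search.

\ttlpar{Suffix arrays.}
Ball inheritance asks for $s_e$, given a handle of $e$, when $S$ is a permutation. Our hard sequences are permutations, and $s_e$ identifies the last wire of the path. Numbering the levels backwards thus proves both lower bounds for ball inheritance.

Kempa and Kociumaka~\cite[Section~3.2]{KK2} reduce ball inheritance to suffix array access on binary texts of length $O(n\log n)$. Their reduction adds $O(n\log n)$ bits, and makes at most one suffix array query and $O(1)$ other probes. Theorem~\ref{thm:lower} gives the following.

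\begin{corollary}
Let $C\ge1$. Suffix array access on binary texts of length at most $N$, in $CN$ bits and with cells of $\Theta(\log N)$ bits, needs $\Omega(\log\log N/\log(2C))$ probes, even with error probability $1/3$.
\end{corollary}

\section{Conclusion and Future Work}

Comparing a query with an element of a Wavelet Trie is cheaper than retrieving the element. In $O(n\log\log n)$ words, Lemma~\ref{lem:compare} takes $O(\log\log\log n)$ time, while $\SelectPrefix$ needs $\Omega(\log\log n/\log\log\log n)$. This difference let us reduce the space for prefix rank and range emptiness at optimal query time.

It remains open whether linear space allows $\log^{o(1)}n$ time for $\SelectPrefix$, or for deterministic $\RankPrefix$. Our hard sequences have fewer than $\log n$ queries per element, so independent sampling is unlikely to give a linear-space bound above $\log\log n$. We have also not optimized construction time or considered updates.

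\appendix
\section{Blind search}\label{app:blind}

\begin{proof}[Proof of Lemma~\ref{lem:blind}]
Let $D=\lceil\sqrt\lambda\,\rceil$. For $i=0,1,2,3$, take every $D^i$-th key and store the $\lcp$ values of consecutive keys taken. This uses $O(k\log\lambda)$ bits. Searching these lists from the sparsest one reduces a query to four searches, each among at most $D$ consecutive keys of a list.

The $\lcp$ values of such a group occupy $o(\lambda)$ bits and determine the shape and branching depths of its Patricia Trie. Descend this trie following the bits of $x$ at the branching depths. A shared table, indexed by the $\lcp$ values, the current node and one half of $x$, performs the descent in two lookups. Its size is $2^{\lambda/2+o(\lambda)}=o(n)$ bits.

The key reached has the largest $\lcp$ with $x$ in the group, and one call gives its value $\ell$. If $\ell=\lambda$, that key is $x$. Otherwise the keys sharing $\ell$ bits with $x$ form a contiguous range, and all differ from $x$ in bit $\ell+1$. That bit of $x$ places it just before or just after the range. A second shared table gives the range from the $\lcp$ values, the index of the key reached, and $\ell$.
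\end{proof}

\end{document}
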